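\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pro}{\mathbb{P}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lau}{(\!(\eps)\!)}
\newcommand{\pow}{[\![\eps]\!]}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spe}{sp}

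\title{Zero-Cycles and $R$-Equivalence\\ on Cubic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth cubic hypersurface of dimension at least two over a field $k$ of characteristic zero, with a rational point. We prove that Manin's commutative Moufang loop $X(k)/R$ is associative, and that its $3$-primary part is isomorphic to the $3$-primary part of the Chow group of zero-cycles of degree zero. In particular, modulo $2$-torsion, every zero-cycle of degree one is rationally equivalent to a rational point. Away from the prime $2$, this settles the effectivity problem for zero-cycles on cubics with a rational point, in every dimension and with the optimal bound. The proof uses rational curves that are tangent to $X$ along a prescribed zero-cycle.
\end{abstract}

\tableofcontents

\section{Introduction}

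The chord-and-tangent construction makes a smooth plane cubic with a rational point into an abelian group. On a cubic hypersurface $X$ of higher dimension it gives no group law on points. Manin \cite{Man86} showed that it does give a composition law on the set $X(k)/R$ of rational points modulo chains of rational curves. The result is a commutative Moufang loop of exponent dividing $6$, and he asked whether loops of point classes on a cubic can fail to be associative.

There is also an abelian group attached to $X$, namely the group $A_0(X)$ of zero-cycles of degree zero modulo rational equivalence. A point $o\in X(k)$ determines a homomorphism
\[
 \iota\colon X(k)/R\longrightarrow A_0(X),\qquad p\longmapsto[p]-[o].
\]
The source involves only rational points and rational curves. The target involves closed points of all degrees and curves of all genera. The \emph{effectivity problem}, which goes back to the work of Coray \cite{Cor76} and Colliot-Th\'el\`ene \cite{CT20} on cubic surfaces, asks whether large degrees are really needed: is every zero-cycle whose degree exceeds some fixed bound rationally equivalent to an effective one?

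\subsection*{Main results}

Throughout, $k$ is a field of characteristic zero, $X\subset\pro^{n+1}_k$ is a smooth cubic hypersurface of dimension $n\geq2$, and $o\in X(k)$.

\paragraph{Effectivity.} Our first result gives a bound that depends neither on the field nor on the dimension.

\begin{theorem}[Corollary \ref{cor:eff}]\label{thm:eff_intro}
For every $\zeta\in A_0(X)$ there is a point $p\in X(k)$ with $2\zeta=[p]-[o]$. Every class of positive degree in $\CH_0(X)$ is the sum of an effective class and a class killed by $2$.
\end{theorem}

\paragraph{$R$-equivalence.} Theorem \ref{thm:eff_intro} is one half of a comparison between the two equivalence relations.

\begin{theorem}[Theorems \ref{thm:assoc} and \ref{thm:main}]\label{thm:main_intro}
The loop $X(k)/R$ is an abelian group. There is a homomorphism $\sigma\colon A_0(X)\to X(k)/R$ such that both $\sigma\iota$ and $\iota\sigma$ are multiplication by $-2$. In particular, $\iota$ is an isomorphism on $3$-primary parts.
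\end{theorem}

Here is the method. Given $m$ general points of $X$, possibly permuted by the Galois group, we look for a rational curve of degree $m$ through $o$ that is tangent to $X$ at each of them. Once the parameters of the points of contact are fixed, this is a square system of linear equations. The curve meets $X$ in $3m-2m-1=m-1$ further points. Repeating the step leads to a single rational point, whose $R$-equivalence class turns out to be independent of the choices.

The main work is to show that this class is additive in the zero-cycle. We do this by letting the parameters degenerate. For three points the different degenerations produce the different bracketings of a triple sum, and associativity follows.

\paragraph{Applications.} Theorem \ref{thm:main_intro} transfers information in both directions. For a cubic surface over a number field or a $p$-adic field, it shows that the $3$-primary part of $X(k)/R$ is finite (Corollary \ref{cor:surf}). For a diagonal cubic of even dimension with a rational point, it shows that every zero-cycle of positive degree is effective, with no torsion correction (Corollary \ref{cor:diag}).

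We do not settle the general problem at the prime $2$. Our curves meet the given cycle with multiplicity two, so they give no information on the $2$-primary kernel and cokernel of $\iota$. The rational point $o$ is also essential to the argument, so we obtain nothing on the existence of rational points.

\subsection*{Background and related work}

\paragraph{Zero-cycles.} Lowering the degree of a point by taking a residual intersection is the idea of Springer's theorem on quadratic forms \cite{Spr52}. Coray \cite{Cor76} developed it for cubic surfaces. Colliot-Th\'el\`ene \cite{CT20} proved that on a smooth cubic surface with a rational point every zero-cycle of degree at least $10$ is effective, and Voisin \cite{Voi25a} sharpened the results on surfaces using vector bundles of rank two. Alexeev and Schreieder \cite{AS26} then completed the proof of the Cassels--Swinnerton-Dyer conjecture for cubic surfaces. On the other hand, Voisin \cite{Voi25b} showed that zero-cycles on Fano manifolds of higher dimension can be unbounded. We know of no earlier effectivity bound, even modulo $2$-torsion, that holds for cubics of all dimensions.

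\paragraph{Loops of point classes.} Manin's construction applies to every \emph{admissible} equivalence relation on $X(k)$, of which $R$-equivalence is the main example. Kanevsky \cite{Kan21} found a non-associative loop on a diagonal cubic surface over $\Q_3(\sqrt{-3})$, for an admissible relation defined by congruences. By Theorem \ref{thm:main_intro}, no such example exists for $R$-equivalence in characteristic zero.

\paragraph{$R$-equivalence and specialization.} We use the birational invariance of $R$-equivalence, due to Colliot-Th\'el\`ene and Sansuc \cite{CTS77}, and its compatibility with specialization \cite{Kol04,Mad05}. Lemma \ref{lem:class} is a form of the birational functoriality of $R$-equivalence studied by Kahn and Sujatha \cite{KS15}.

\subsection*{Plan of the paper}

Section \ref{sec:R} collects what we need on $R$-equivalence. Section \ref{sec:curves} constructs the tangent curves and computes two of their degenerations. Section \ref{sec:sigma} attaches a class to each \'etale cycle, and proves associativity and additivity. Section \ref{sec:chow} passes to rational equivalence and gives the applications.

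\subsection*{Notations and conventions}

\begin{itemize}
\item All fields contain $k$. We write $\pi(K)=X(K)/R$, and $\Res_{L/K}$ for Weil restriction. The class of the intersection of $X$ with a line is $h\in\CH_0(X)$.
\item $X$ is defined by a cubic form $f$. A point and a vector representing it are denoted by the same letter. We put $\pair{p}{q}=\sum_i q_i\,\partial_if(p)$. This is quadratic in $p$ and linear in $q$, and
\begin{equation}\label{eq:polar}
 f(\lambda p+\mu q)=\lambda^3f(p)+\lambda^2\mu\pair{p}{q}+\lambda\mu^2\pair{q}{p}+\mu^3f(q).
\end{equation}
\item If $p,q\in X$ span a line not contained in $X$, then $p\circ q$ is the third point of intersection of that line with $X$.
\end{itemize}

\section{$R$-equivalence on cubic hypersurfaces}\label{sec:R}

\subsection{Class functions}

We rely on two known facts.

\begin{proposition}\label{prop:known}
Let $W$ be a smooth projective variety over a field $K$ of characteristic zero.
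\begin{enumerate}
\item \textup{(\cite{Kol04,Mad05})} The reduction map $W(K\lau)=W(K\pow)\to W(K)$ induces a map $\spe\colon W(K\lau)/R\to W(K)/R$.
\item \textup{(\cite[Proposition 10]{CTS77})} If $W'\to W$ is a composition of blow-ups with smooth centres, then $W'(K)/R\to W(K)/R$ is bijective.
\end{enumerate}
\end{proposition}

The composite $\pi(K)\to\pi(K\lau)\xrightarrow{\spe}\pi(K)$ is the identity. The next definition lets us check identities on generic points only.

\begin{definition}
Let $Y$ be a smooth, geometrically integral, quasi-projective $K$-variety. A \textbf{class function} on $Y$ is a collection of maps $c\colon Y(K')\to\pi(K')$, one for each extension $K'/K$, which commutes with field extensions and satisfies $\spe(c(y))=c(y(0))$ for all $y\in Y(K'\pow)$.
\end{definition}

\begin{lemma}\label{lem:class}
Evaluation at the generic point is a bijection from the set of class functions on $Y$ to $\pi(K(Y))$. If $Y$ is projective, every class function is constant on $R$-equivalence classes.
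\end{lemma}

\begin{proof}
Let $y\in Y(K')$. Choose \'etale coordinates on $Y_{K'}$ centred at $y$, and substitute for them elements of $\eps K'\pow$ that are algebraically independent over $K'$. This gives a point of $Y(K'\pow)$ which reduces to $y$ and whose generic fibre lies over the generic point of $Y$. So $c(y)$ is determined by the generic value of $c$.

Conversely, represent an element of $\pi(K(Y))$ by a rational map $\varphi\colon Y\dashrightarrow X$. By Hironaka's theorem there are a smooth projective compactification $\overline Y$ and a composition $b\colon\widetilde Y\to\overline Y$ of blow-ups with smooth centres such that $\varphi$ extends to a morphism on $\widetilde Y$. By Proposition \ref{prop:known}, the maps
\[
 Y(K')\longrightarrow\overline Y(K')/R\xrightarrow{\ b^{-1}\ }\widetilde Y(K')/R\xrightarrow{\ \varphi\ }\pi(K')
\]
form a class function with the given generic value. Taking $\overline Y=Y$ proves the last assertion.
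\end{proof}

\begin{remark}\label{rmk:class}
It follows that a class function on a dense open subset of $Y$ extends uniquely to $Y$. If $Y$ is projective, a class function on a dense open subset of $Y\times\pro^r$ therefore comes from a unique class function on $Y$.
\end{remark}

\subsection{Manin's loop}

By Lemma \ref{lem:class}, the rational map $(p,q)\mapsto p\circ q$ induces an operation $\circ$ on $\pi(K)$ that commutes with field extensions and with $\spe$. Put $e(x)=x\circ x$.

If $p,q$ lie on a smooth plane section $C$, then the composite of their classes is represented by the usual third point on $C$, the tangent line being used when $p=q$. This follows by moving $q$ along an arc in $C$. For any $p,q\in X(K)$ and any representative $r$ of the composite of their classes, we have
\begin{equation}\label{eq:line}
 [p]+[q]+[r]=h\quad\text{in }\CH_0(X_K).
\end{equation}
Indeed, this is clear for general pairs, and it specializes to all pairs by \cite[\S20.3]{Ful98}.

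The following identities are due to Manin \cite{Man86}; we recall the argument.

\begin{lemma}\label{lem:ident}
For $a,x,y\in\pi(K)$ we have $x\circ y=y\circ x$, $x\circ(x\circ y)=y$, and
\[
 e(x\circ y)=e(x)\circ e(y),\qquad (a\circ x)\circ(a\circ y)=e(a)\circ(x\circ y),\qquad e(e(x))=e(x).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:class} we may take independent generic points. Three such points span a plane that cuts out a smooth cubic curve, and the first four identities follow from the group law on that curve.

For the last one, let $p$ be the generic point. The tangent hyperplane section at $p$ is a geometrically integral cubic hypersurface of dimension $n-1\geq1$ with a double point at $p$. Projection from $p$ identifies a dense open subset $S$ of it with an open subset of $\pro^{n-1}$. So all rational points of $S$ are $R$-equivalent. A general plane section through $p$ shows that their class is $e(p)$. Finally, the line through two general rational points of $S$ meets $X$ again in a point of $S$.
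\end{proof}

Let $E(K)=\{x\in\pi(K)\mid x\circ x=x\}$. By the lemma, $E(K)$ is closed under $\circ$, and $e$ is a retraction of $\pi(K)$ onto $E(K)$ that respects $\circ$. For $p\in X(K)$ we write $\bar p=e(p)\in E(K)$.

\begin{proposition}[{\cite[Chapter II, \S\S13--14]{Man86}}]\label{prop:manin}
The operation $x+y=o\circ(x\circ y)$ makes $\pi(K)$ a commutative Moufang loop with origin $o$. This loop is the direct product of an abelian group killed by $2$ and a loop killed by $3$.
\end{proposition}

Manin assumes that there is a sufficiently general rational point. This holds here because $X$ is unirational over $k$ \cite{Kol02}. By \eqref{eq:line}, the map $\iota\colon\pi(K)\to A_0(X_K)$ is a homomorphism.

\begin{setting}\label{set:o}
From now on we choose $o\in X(k)$ with class in $E(k)$. Then $-x=o\circ x$, $x\circ y=-(x+y)$ and $e(x)=-2x$. Hence $E(K)$ is the factor killed by $3$ in Proposition \ref{prop:manin}. Moreover $h=3[o]$ by \eqref{eq:line}.
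\end{setting}

This choice loses nothing. Once we know that $\pi(K)$ is a group for this origin, the addition for another origin $o'$ is $x+y-o'$. Translation by $o'$ identifies the two groups, together with the two maps $\iota$.

\begin{lemma}\label{lem:six}
The group $A_0(X_K)$ is killed by $6$.
\end{lemma}

\begin{proof}
It is generated by the classes $[P]-\deg(P)[o]$, where $P$ is a closed point. Such a class is the push-forward of an element of $\iota(\pi(K(P)))$, and this subgroup is killed by $6$.
\end{proof}

\section{Rational curves tangent along a zero-cycle}\label{sec:curves}

\subsection{The residual cycle}

\begin{definition}
An \textbf{\'etale cycle} of degree $m\geq1$ over $K$ is a pair $z=(L,p)$, up to isomorphism, where $L$ is an \'etale $K$-algebra of degree $m$ and $p\in X(L)$. The product of algebras defines the union $z_1\sqcup z_2$. An \'etale cycle $z'$ over $K\lau$ \textbf{specializes} to $z$, written $z'\rightsquigarrow z$, if it has the form $(L\otimes_KK\lau,p')$ with $p'$ reducing to $p$.
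\end{definition}

\begin{setting}
Let $z=(L,p)$ have degree $m\geq2$, let $t$ be a generator of the $K$-algebra $L$, and let $q\in X(K)$. Over $\overline K$ these give points $p_1,\dots,p_m\in X$ and distinct scalars $t_1,\dots,t_m$. Put $P(s)=\prod_j(s-t_j)$. Consider the vector-valued rational function
\begin{equation}\label{eq:curve}
 x(s)=q+\sum_{j=1}^m\frac{c_j\,p_j}{s-t_j}
\end{equation}
and the linear system
\begin{equation}\label{eq:system}
 \pair{p_i}{q}+\sum_{j\neq i}\frac{\pair{p_i}{p_j}}{t_i-t_j}\,c_j=0,\qquad i=1,\dots,m.
\end{equation}
\end{setting}

Write $x(s)=c_ip_i/(s-t_i)+y_i(s)$. The $i$-th equation says that $\pair{p_i}{y_i(t_i)}=0$. By \eqref{eq:polar}, it implies that $f(x(s))$ has at most a simple pole at $t_i$. Since $f(q)=0$, every solution of \eqref{eq:system} therefore satisfies
\begin{equation}\label{eq:g}
 f(x(s))=\frac{g(s)}{P(s)},\qquad\deg g\leq m-1 .
\end{equation}
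Expanding at infinity, we find that the coefficient of $s^{m-1}$ in $g$ is
\begin{equation}\label{eq:beta}
 \beta=\sum_jc_j\pair{q}{p_j}.
\end{equation}

\begin{definition}
The pair $(z,t)$ is \textbf{admissible for} $q$ if
\begin{enumerate}
\item the system \eqref{eq:system} has a unique solution;
\item $g$ has degree $m-1$ and $gP$ is square-free;
\item $x(s)$ is non-zero at every root of $g$.
\end{enumerate}
In this case $x(s)$ is defined over $K$, by uniqueness. The \textbf{residual cycle} is the \'etale cycle of degree $m-1$ given by
\[
 D_q(z,t)=\bigl(K[s]/(g),\ x\bmod g\bigr).
\]
\end{definition}

These notions do not depend on the vectors chosen to represent the points, and admissibility is an open condition on $(p,t,q)$. By \eqref{eq:g}, to verify (2) it is enough to show that $f(x(s))$ is not identically zero and has $m-1$ distinct zeros in $\aff^1\setminus\{t_1,\dots,t_m\}$. Multiplying $t$ by $\lambda\in K^\times$ multiplies each $c_j$, and hence $\beta$, by $\lambda$. It changes neither admissibility nor the residual cycle.

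For $z=(L,p)$ of degree $m$, put $\cl(z)=p_*[\Spec L]-m[o]\in A_0(X_K)$.

\begin{lemma}\label{lem:chow}
If $(z,t)$ is admissible for $o$, then $\cl(D_o(z,t))=-2\cl(z)$.
\end{lemma}

\begin{proof}
The vector $P(s)x(s)$ is polynomial of degree $m$, and $f(Px)=P^2g$. Each $c_i$ is non-zero, because $f(x(s))$ has a pole at $t_i$. Together with condition (3), this shows that $Px$ vanishes nowhere. So it defines a morphism $\pro^1\to\pro^{n+1}$ of degree $m$, under which $X$ pulls back to the divisor $2\{P=0\}+\{g=0\}+\infty$. The push-forward of this divisor to $X$ has class $mh=3m[o]$.
\end{proof}

\begin{lemma}[Two points]\label{lem:two}
Let $q\in X(K)$. For a general \'etale cycle $z$ of degree $2$ and any generator $t$, the pair $(z,t)$ is admissible for $q$. If $w=p_1\circ p_2\in X(K)$, then $D_q(z,t)$ is a point of class $q\circ e(w)$.
\end{lemma}

\begin{proof}
The points $q,p_1,p_2$ span a general plane through $q$. It cuts out a smooth cubic $C$, on which $p_1$ and $p_2$ are general. Thus $\pair{p_1}{p_2}$, $\pair{p_2}{p_1}$ and both $\pair{p_i}{q}$ are non-zero. Hence \eqref{eq:system} has a unique solution, and $c_1c_2\neq0$. So $x(s)$ parametrizes a smooth conic, which meets $C$ in a divisor $q+2p_1+2p_2+r$. On $C$ we have $r\sim2h-q-2p_1-2p_2$. For general $p_1,p_2$ this point differs from $q,p_1,p_2$, which proves admissibility. The same linear equivalence gives $r=q\circ(w\circ w)$ on $C$.
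\end{proof}

\subsection{Two degenerations}

In the next two proofs we compute after a finite Galois extension of $K$ that splits all the algebras involved. Zeros obtained from Hensel's lemma are permuted by the Galois group in the same way as their reductions, so the conclusions hold over $K$.

\begin{lemma}[Adding a point]\label{lem:point}
Let $p,q\in X(K)$ satisfy $\pair{p}{q}\pair{q}{p}\neq0$, and let $(z,t)$ be admissible for $p$. Over $K\lau$, give $z\sqcup p$ the parameters $t'=(t,\eps^{-1})$. Then $(z\sqcup p,t')$ is admissible for $q$, and
\[
 D_q(z\sqcup p,t')\rightsquigarrow D_p(z,t)\sqcup(p\circ q).
\]
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_m$ be the geometric points of $z$. Let $x^0(s)=p+\sum_jc^0_jp_j/(s-t_j)$ be the curve attached to $(z,t)$ and $p$, so that $\beta=\sum_jc_j^0\pair{p}{p_j}\neq0$. We look for a scalar multiple of the new curve in the form
\[
 x(s)=\lambda q+\frac{p}{1-\eps s}+\sum_{j=1}^m\frac{c_j\,p_j}{s-t_j}.
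\]
The conditions at $t_1,\dots,t_m$ and at $\eps^{-1}$ are
\begin{align*}
 \lambda\pair{p_i}{q}+\frac{\pair{p_i}{p}}{1-\eps t_i}+\sum_{j\neq i}\frac{\pair{p_i}{p_j}}{t_i-t_j}\,c_j&=0,\qquad i=1,\dots,m,\\
 \lambda\pair{p}{q}+\eps\sum_j\frac{\pair{p}{p_j}}{1-\eps t_j}\,c_j&=0 .
\end{align*}
Modulo $\eps$ this system in $(\lambda,c_1,\dots,c_m)$ is invertible, with solution $(0,c^0)$. So it has a unique solution, given by power series with
\[
 c_j=c_j^0+O(\eps),\qquad\lambda=\lambda_1\eps+O(\eps^2),\qquad\lambda_1=-\beta/\pair{p}{q}\neq0 .
\]
If we also let the coefficient of $p$ vary, we get $m+1$ independent homogeneous equations in $m+2$ unknowns, and $\lambda$ does not vanish on their line of solutions. Hence \eqref{eq:system} has a unique solution for $(z\sqcup p,t')$, and the corresponding curve is $\lambda^{-1}x(s)$.

We must now find $m$ zeros of $f(x(s))$. Since $x(s)\equiv x^0(s)$ modulo $\eps$, the $m-1$ simple zeros of $f(x^0(s))$ lift by Hensel's lemma. The resulting points of $X$ reduce to $D_p(z,t)$. For the remaining zero, substitute $s=u/\eps^2$. Then
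\[
 \eps^{-1}x(u/\eps^2)\equiv\lambda_1q-\frac{p}{u}\pmod\eps,\qquad
 f\Bigl(\lambda_1q-\frac pu\Bigr)=-\frac{\lambda_1^2\pair{q}{p}}{u}+\frac{\lambda_1\pair{p}{q}}{u^2}.
\]
The last function has a simple zero at some $u\neq0,\infty$, and the corresponding point is $p\circ q$. This zero lifts as well. It has valuation $-2$ in the coordinate $s$, so it differs from the other zeros and from all the poles.
\end{proof}

\begin{corollary}\label{cor:generic}
For every point $q$ of $X$ and every $m\geq2$, a general pair $(z,t)$ of degree $m$ is admissible for $q$.
\end{corollary}

\begin{proof}
We may assume that $K$ is algebraically closed, and it suffices to find one admissible pair over some extension of $K$. The case $m=2$ is Lemma \ref{lem:two}. For the inductive step, note that $\pair{\cdot}{q}$ and $\pair{q}{\cdot}$ are non-zero forms of degrees $2$ and $1$, as $X$ is smooth. So there is $p\in X(K)$ with $\pair{p}{q}\pair{q}{p}\neq0$. Apply Lemma \ref{lem:point} to a pair of degree $m-1$ that is admissible for $p$.
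\end{proof}

\begin{lemma}[Separating two cycles]\label{lem:clusters}
Let $(z_1,t^{(1)})$ and $(z_2,t^{(2)})$ be admissible for $q$. There are parameters $t'$ over $K\lau$ such that $(z_1\sqcup z_2,t')$ is admissible for $q$, and
\[
 D_q(z_1\sqcup z_2,t')\rightsquigarrow D_q(z_1,t^{(1)})\sqcup D_q(z_2,t^{(2)})\sqcup q .
\]
\end{lemma}

\begin{proof}
Let $x_1,x_2$ be the two curves, and let $\beta_1,\beta_2\neq0$ be their invariants \eqref{eq:beta}. After rescaling $t^{(2)}$ we may assume that $\beta_1+\beta_2\neq0$. Index the geometric points of $z_1$ and $z_2$ by disjoint sets $I$ and $J$, and take $t'=(\eps t^{(1)},1+\eps t^{(2)})$. Write the new curve as
\[
 x(s)=q+\sum_{j\in I}\frac{\eps c_j\,p_j}{s-\eps t_j}+\sum_{j\in J}\frac{\eps c_j\,p_j}{s-1-\eps t_j}.
\]
In the unknowns $c_j$, the system \eqref{eq:system} has power series coefficients. Modulo $\eps$ it is the direct sum of the systems for $z_1$ and $z_2$. So it has a unique solution, which reduces to the two given ones.

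It follows that $x(\eps u)\equiv x_1(u)$ and $x(1+\eps u)\equiv x_2(u)$ modulo $\eps$. Hensel's lemma gives $|I|-1$ zeros of $f(x(s))$ with $s\equiv0$ and $|J|-1$ zeros with $s\equiv1$. They are distinct and avoid the poles, and the corresponding points reduce to the two residual cycles. In the coordinate $s$ itself we have $x(s)\equiv q$ and
\[
 \eps^{-1}f(x(s))\equiv\frac{\beta_1}{s}+\frac{\beta_2}{s-1}\pmod\eps .
\]
The right-hand side has a simple zero at $\beta_1/(\beta_1+\beta_2)\notin\{0,1\}$. Its lift gives a point reducing to $q$. We have now found all $|I|+|J|-1$ zeros.
\end{proof}

\section{The class of an \'etale cycle}\label{sec:sigma}

\subsection{Construction}

\begin{proposition}\label{prop:sigma}
There is a unique way to attach an element $\sigma(z)\in E(K)$ to every \'etale cycle $z$ over every field $K$ so that:
\begin{enumerate}
\item $\sigma$ commutes with field extensions;
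\item if $z'\rightsquigarrow z$, then $\spe(\sigma(z'))=\sigma(z)$;
\item $\sigma(p)=\bar p$ for $p\in X(K)$;
\item $\sigma(z)=\sigma(D_o(z,t))$ whenever $(z,t)$ is admissible for $o$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on the degree $m$, the case $m=1$ being given by (3). Let $L$ be an \'etale $K$-algebra of degree $m\geq2$, and put $Y=\Res_{L/K}X_L$. This is a smooth, projective, geometrically integral variety. By Corollary \ref{cor:generic}, the pairs admissible for $o$ form a dense open subset $U$ of $Y\times\Res_{L/K}\aff^1\cong Y\times\aff^m$.

The map $(z,t)\mapsto\sigma(D_o(z,t))$ is a class function on $U$. Indeed, for a point of $U(K'\pow)$ the algebra $K'\pow[s]/(g)$ is finite \'etale over $K'\pow$, so it is extended from $K'$. Hence the residual cycle of the generic fibre specializes to that of the special fibre, and (2) applies in degree $m-1$.

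By Remark \ref{rmk:class}, this function comes from a unique class function on $Y$, which we take as the definition of $\sigma$. Its values are fixed by $e$, since this holds generically. By uniqueness, it is compatible with isomorphisms of $L$ and with extensions of $K$. This gives (1), (2) and (4) in degree $m$. Conversely, these properties force our definition.
\end{proof}

Combining (1), (2) and (4) with Lemmas \ref{lem:point} and \ref{lem:clusters}, we obtain two rules. We omit the parameters from the notation. If $z$ has parameters admissible for $p$, and $\pair{p}{o}\pair{o}{p}\neq0$, then
\begin{equation}\label{eq:rule1}
 \sigma(z\sqcup p)=\sigma\bigl(D_p(z)\sqcup(p\circ o)\bigr).
\end{equation}
If $z_1$ and $z_2$ have parameters admissible for $o$, then
\begin{equation}\label{eq:rule2}
 \sigma(z_1\sqcup z_2)=\sigma\bigl(D_o(z_1)\sqcup D_o(z_2)\sqcup o\bigr).
\end{equation}

The identities proved in the rest of this section are equalities of class functions on products of Weil restrictions of $X$. By Lemma \ref{lem:class} and Remark \ref{rmk:class}, we may check them with all cycles, points and parameters generic and independent. The hypotheses of the two rules then hold by Corollary \ref{cor:generic}.

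\subsection{Associativity}

\begin{theorem}\label{thm:assoc}
The loop $\pi(K)$ is an abelian group.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:manin} and Setting \ref{set:o}, it is enough to show that $E(K)$ is associative. Lemma \ref{lem:two} gives
\begin{equation}\label{eq:sigma2}
 \sigma(p\sqcup q)=o\circ(\bar p\circ\bar q)=\bar p+\bar q
\end{equation}
for generic $p,q$, and hence for all $p,q$. For generic $p,q,r$, the same lemma gives $\sigma(D_r(p\sqcup q))=\bar r\circ(\bar p\circ\bar q)$. Using \eqref{eq:rule1}, \eqref{eq:sigma2} and Lemma \ref{lem:ident}, we find
\begin{align*}
 \sigma(p\sqcup q\sqcup r)&=o\circ\Bigl(\bigl(\bar r\circ(\bar p\circ\bar q)\bigr)\circ(\bar r\circ o)\Bigr)\\
 &=o\circ\Bigl(\bar r\circ\bigl((\bar p\circ\bar q)\circ o\bigr)\Bigr)=(\bar p+\bar q)+\bar r .
\end{align*}
So this holds for all $p,q,r\in X(K)$. The left-hand side is symmetric in the three points, and every element of $E(K)$ has the form $\bar p$. Hence $(x+y)+w=(y+w)+x=x+(y+w)$ in $E(K)$.
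\end{proof}

\subsection{Additivity}

We now know that $E(K)$ is an abelian group killed by $3$, in which $x\circ y=-x-y$ and $\sigma(o)=0$.

\begin{proposition}\label{prop:add}
For all \'etale cycles $z_1,z_2$ over $K$ we have $\sigma(z_1\sqcup z_2)=\sigma(z_1)+\sigma(z_2)$.
\end{proposition}

\begin{proof}
We use induction on the total degree $m$, over all fields at once. The case $m=2$ is \eqref{eq:sigma2}. Let $m\geq3$.

\medskip\noindent\textbf{Step 1: both cycles have degree at least $2$.}
The cycle on the right of \eqref{eq:rule2} has degree $m-1$. By induction its class is $\sigma(D_o(z_1))+\sigma(D_o(z_2))$, which equals $\sigma(z_1)+\sigma(z_2)$. This proves the assertion in degree $m$ for generic cycles of this kind, and hence for all of them.

\medskip\noindent\textbf{Step 2: change of base point.}
Let $z$ be a generic cycle of degree $m-1$ and let $p$ be a generic point. We claim that
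\begin{equation}\label{eq:base}
 \sigma(D_p(z))=\sigma(z)-\bar p .
\end{equation}
If $m=3$, then in the notation of Lemma \ref{lem:two} we have $\sigma(D_p(z))=-\bar p-\bar w$ and $\sigma(z)=-\bar w$, as required.

Let $m\geq4$. We introduce one more generic point $q$. This is harmless, because an equality that does not involve $q$ can afterwards be specialized at $q=o$. We compute $\sigma(z\sqcup p\sqcup q)$ in two ways. Each computation leads to the union of a cycle of degree $m-2\geq2$ and a cycle of degree $2$, to which Step 1 applies.

First, \eqref{eq:rule2} for the cycles $z$ and $p\sqcup q$, together with \eqref{eq:sigma2}, gives
\[
 \sigma(z\sqcup p\sqcup q)=\sigma(D_o(z))+\sigma\bigl(D_o(p\sqcup q)\sqcup o\bigr)=\sigma(z)+\bar p+\bar q .
\]
Second, pass to $K\lau$ and give $z\sqcup p$ the parameters $t'$ of Lemma \ref{lem:point}, which are admissible for $q$. Over this field, \eqref{eq:rule1} gives
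\[
 \sigma(z\sqcup p\sqcup q)=\sigma\bigl(D_q(z\sqcup p,t')\sqcup(q\circ o)\bigr).
\]
We apply $\spe$ and use Lemma \ref{lem:point} to obtain
\[
 \sigma(z\sqcup p\sqcup q)=\sigma\bigl(D_p(z)\sqcup(p\circ q)\sqcup(q\circ o)\bigr)=\sigma(D_p(z))-\bar p-2\bar q .
\]
Comparing the two results gives $\sigma(D_p(z))=\sigma(z)+2\bar p+3\bar q$, which is \eqref{eq:base}.

\medskip\noindent\textbf{Step 3: one cycle is a point.}
By \eqref{eq:rule1}, the induction hypothesis and \eqref{eq:base},
\[
 \sigma(z\sqcup p)=\sigma(D_p(z))-\bar p=\sigma(z)-2\bar p=\sigma(z)+\bar p.\qedhere
\]
\end{proof}

\section{Comparison with the Chow group}\label{sec:chow}

\subsection{Rational equivalence}

A closed point of $X_K$, together with its residue field, is an \'etale cycle. Extending linearly, we obtain a homomorphism $\sigma$ from the group of zero-cycles on $X_K$ to $E(K)$.

\begin{theorem}\label{thm:main}
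The homomorphism $\sigma$ factors through $\CH_0(X_K)$. We have $\sigma\iota=-2$ on $\pi(K)$ and $\iota\sigma=-2$ on $A_0(X_K)$. Hence $\iota$ and $\sigma$ are mutually inverse isomorphisms between $E(K)$ and the $3$-primary part of $A_0(X_K)$.
\end{theorem}

The first assertion comes from a reciprocity law on curves.

\begin{lemma}\label{lem:recip}
Let $C$ be a smooth connected projective curve over $K$, and let $\gamma\colon C\to X_K$ be a morphism. Define a homomorphism $\nu\colon\Div(C)\to E(K)$ on closed points by $\nu(Q)=\sigma(K(Q),\gamma|_Q)$. Then $\nu$ vanishes on principal divisors.
\end{lemma}

\begin{proof}
First let $F,F'$ be linearly equivalent reduced effective divisors. We show that $\nu(F)=\nu(F')$. After removing common points, we may assume that they are disjoint and non-empty. They are then the fibres over $0$ and $\infty$ of a finite morphism $C\to\pro^1_K$, which is \'etale over an open set $B$ containing $0$ and $\infty$. Sending a point of $B$ to $\sigma$ of its fibre is a class function, by Proposition \ref{prop:sigma}(1) and (2). It is constant on $B(K)$ by Remark \ref{rmk:class}. By Proposition \ref{prop:add}, its values at $0$ and $\infty$ are $\nu(F)$ and $\nu(F')$.

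Let $\Gamma$ be the subgroup of $\Div(C)$ generated by all such differences $F-F'$. It remains to show that $\Gamma$ contains every principal divisor. Fix a reduced effective divisor $H$ of such large degree that $|H+F|$ is base-point-free for every effective $F$. We claim that for every effective $F$, the divisor $H+F$ is congruent modulo $\Gamma$ to a reduced effective divisor $F^\natural$. This holds for $F=0$. Suppose that it holds for $F$, and let $Q$ be a closed point. By Bertini's theorem there is a reduced divisor $F'\in|F^\natural|$ that avoids $Q$, and we may take $(F+Q)^\natural=F'+Q$. This proves the claim. If now $F_1\sim F_2$ are effective, then $F_1^\natural\sim F_2^\natural$, and therefore $F_1-F_2\in\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be a closed point of $X_K$ with residue field $L$, and let $L'/L$ be a finite field extension. The curve $\pro^1_L$ has a closed point with residue field $L'$, and this point is linearly equivalent to $[L':L]$ times an $L$-point. Applying Lemma \ref{lem:recip} to the constant map $\pro^1_L\to P$ gives $\sigma(L',P)=[L':L]\,\sigma(L,P)$. Consequently, in the situation of that lemma we have $\nu(F)=\sigma(\gamma_*F)$ for every divisor $F$. The push-forwards of principal divisors generate rational equivalence, so $\sigma$ factors through $\CH_0(X_K)$.

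For $p\in X(K)$ we have $\sigma\iota(p)=\bar p=-2p$. To compute $\iota\sigma$, we show that
\begin{equation}\label{eq:final}
 \iota(\sigma(z))=-2\cl(z)
\end{equation}
for every \'etale cycle $z$, by induction on the degree. In degree one this follows from $\bar p=-2p$. If $(z,t)$ is admissible for $o$, then Lemmas \ref{lem:chow} and \ref{lem:six} give
\[
 \iota(\sigma(z))=\iota(\sigma(D_o(z,t)))=-2\cl(D_o(z,t))=4\cl(z)=-2\cl(z).
\]
An arbitrary $z$ of degree at least $2$ is the specialization of a cycle over $K\lau$ with admissible parameters, by Corollary \ref{cor:generic} and the construction of arcs in Lemma \ref{lem:class}. Both sides of \eqref{eq:final} commute with specialization, by Proposition \ref{prop:sigma}(2) and \cite[\S20.3]{Ful98}. So \eqref{eq:final} holds for all $z$.

The classes $\cl(P)$ of closed points generate $A_0(X_K)$, and $\sigma(o)=0$. Hence $\iota\sigma=-2$. Finally, both groups are killed by $6$, so $-2$ acts as the identity on their $3$-primary parts.
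\end{proof}

\subsection{Effectivity and finiteness}

\begin{corollary}\label{cor:eff}
For every $\zeta\in A_0(X)$ there is $p\in X(k)$ with $2\zeta=[p]-[o]$. Every class of degree $d\geq1$ in $\CH_0(X)$ has the form $[p]+(d-1)[o]+\tau$ with $p\in X(k)$ and $2\tau=0$.
\end{corollary}

\begin{proof}
For the first assertion, take $p$ in the class $\sigma(-\zeta)$. For the second, write the class as $d[o]+\zeta$ with $\zeta\in A_0(X)$. Then $\zeta=\iota\sigma(\zeta)+3\zeta$, and $3\zeta$ is killed by $2$.
\end{proof}

\begin{corollary}\label{cor:diag}
Suppose that $X$ becomes rational over an extension of $k$ of odd degree. Then every zero-cycle of positive degree on $X$ is rationally equivalent to a sum of rational points. This applies to every smooth diagonal cubic of even dimension $n\geq2$ with a rational point.
\end{corollary}

\begin{proof}
The group $A_0$ vanishes on smooth projective rational varieties. By restriction and push-forward, $A_0(X)$ is then killed by an odd integer, so $\tau=0$ in Corollary \ref{cor:eff}.

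Adjoining cube roots of the coefficients, by a tower of extensions of degree $1$ or $3$, turns a diagonal cubic into the Fermat cubic. In even dimension the latter contains the two disjoint linear spaces $\{x_{2i}+\omega x_{2i+1}=0\text{ for all }i\}$ of dimension $n/2$, one for each primitive cube root of unity $\omega$. This pair is defined over $\Q$. Taking the third point on the lines joining the two spaces shows that the Fermat cubic is rational over $\Q$.
\end{proof}

\begin{corollary}
The $3$-primary part of $X(k)/R$ injects into $X(L)/R$ for every finite extension $L/k$ of degree prime to $3$.
\end{corollary}

\begin{proof}
The corresponding statement for $A_0$ follows by restriction and push-forward. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:surf}
Let $X$ be a smooth cubic surface with a rational point over $k$.
\begin{enumerate}
\item If $k$ is finitely generated over $\Q$, or is a $p$-adic field, then $X(k)/R$ is the product of a finite abelian group killed by $3$ and a group killed by $2$.
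\item If $k$ is a $p$-adic field and $X$ has good reduction, then $X(k)/R$ is killed by $2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Colliot-Th\'el\`ene \cite{CT83} proved that, for a smooth projective geometrically rational surface with a rational point, the group $A_0$ is finite over the fields in (1) and vanishes in the situation of (2). The result follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
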